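\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The spectra of pseudo-automorphisms]{The spectra of pseudo-automorphisms on the blowups of projective spaces}
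\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvalues of a pseudo-automorphism of a smooth projective $n$-fold on the N\'eron--Severi group satisfy inequalities which come from the Hodge index theorem. We show that for every $n\ge 3$ there is no other restriction, up to taking powers and apart from the cases of equality. Every unimodular matrix which satisfies the strict inequalities has a power realized by a pseudo-automorphism of an iterated blowup of $\PP^n$ with no invariant fibration or foliation. In the same sense, this determines the first dynamical degrees of pseudo-automorphisms in each dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, the ground field is $\C$.

A birational map between smooth projective varieties is a {\it pseudo-isomorphism} if neither it nor its inverse contracts a divisor. A self-map $f: X \dashrightarrow X$ of this kind is a {\it pseudo-automorphism}, and it induces an automorphism $f^*$ of the N\'eron--Severi lattice $N^1(X)$. If $n = \dim X$, the spectral radii of $f^*$ and of its inverse are the dynamical degrees $d_1(f)$ and $d_{n-1}(f)$. For $n=2$, the number $d_1(f)$ is $1$, a quadratic unit or a Salem number (cf.~\cite{DF}). We ask which numbers, and more generally which matrices, occur when $n \ge 3$.

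Our answer is as follows.

\begin{theorem}\label{ThA}
Let $n \ge 3$. Let $A \in \GL_d(\Z)$ have eigenvalues $\lambda, \nu_2, \dots, \nu_{d-1}, \mu^{-1}$, listed with multiplicity, where $\lambda, \mu > 1$ are real. Suppose that
\begin{gather}
\lambda < \mu^{n-1}, \qquad \mu < \lambda^{n-1}, \label{H1}\\
\max\{\mu^{-2}, \lambda^{-(n-2)}\} < |\nu_i|^2 < \min\{\lambda^2, \mu^{n-2}\} \qquad (1 < i < d). \label{H2}
\end{gather}
Then for every sufficiently large even integer $k$ there are an iterated blowup $X \to \PP^n$ along smooth centers and a pseudo-automorphism $f$ of $X$ such that:
\begin{itemize}
\item[(1)] $d_1(f) = \lambda^k$ and $d_{n-1}(f) = \mu^k$;
\item[(2)] the restriction of $f^*$ to some invariant subspace of $H^2(X, \Q)$ is conjugate to $A^k$;
\item[(3)] no positive iterate of $f$ preserves a $($possibly singular$)$ algebraic distribution of rank strictly between $0$ and $n$.
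\end{itemize}
In particular, every positive iterate of $f$ is primitive: it preserves no rational fibration over a base of dimension strictly between $0$ and $n$.
\end{theorem}

The hypotheses are optimal apart from the cases of equality. Indeed, if $f$ is a pseudo-automorphism of {\it any} smooth projective $n$-fold and $d_1(f)>1$, then $A=f^*$ satisfies \eqref{H1} and \eqref{H2} with $\le$ in place of $<$. This follows from the log-concavity of dynamical degrees and a theorem of Truong \cite{Tr}; see Proposition \ref{nec}.

A real algebraic unit $\lambda > 1$ is a {\it Perron unit} (resp. a {\it weak Perron unit}) if all its other conjugates have modulus $< \lambda$ (resp. $\le \lambda$). We say that $\lambda$ {\it occurs in dimension $n$} if some positive power of $\lambda$ is the first dynamical degree of a pseudo-automorphism of a smooth projective $n$-fold.

\begin{corollary}\label{Cor1}
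Let $\lambda$ be a Perron unit, and let $\lambda = \lambda_1, \lambda_2, \dots, \lambda_d$ be its conjugates in order of non-increasing modulus. Consider the following conditions.
\begin{itemize}
\item[(1)] For $n \ge 4$: \ $|\lambda_d| > \lambda^{-(n-1)}$ and $|\lambda_{d-1}| > \lambda^{-(n-2)/2}$.
\item[(2)] For $n = 3$: \ either $|\lambda_d| > \lambda^{-1/2}$, or
$$\lambda^{-2} < |\lambda_d| < \lambda^{-1/2} \quad\text{and}\quad \lambda^{-1/2} < |\lambda_i| < |\lambda_d|^{-1/2} \quad (1 < i < d).$$
\end{itemize}
If the condition holds, then $\lambda$ occurs in dimension $n$, by a primitive pseudo-automorphism of an iterated blowup of $\PP^n$. Conversely, if $\lambda$ occurs in dimension $n$, then the condition holds with non-strict inequalities.
\end{corollary}

For instance, the Pisot number $1.3802\dots$, a root of $x^4 - x^3 - 1$, occurs in dimension three. The real root $1.1673\dots$ of $x^5 - x - 1$ has two conjugates of modulus $0.842\dots$, and it occurs in dimension $n$ exactly when $n \ge 5$.

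If the dimension may vary, no power is needed.

\begin{corollary}\label{Cor2}
A real number $\lambda > 1$ is the first dynamical degree of a pseudo-automorphism of an iterated blowup, along smooth centers, of a product of projective spaces if and only if $\lambda$ is a weak Perron unit.
\end{corollary}

For rational surfaces, McMullen \cite{Mc} realized the Coxeter elements by automorphisms, and Uehara \cite{Ue} showed that the dynamical degrees are exactly the spectral radii of elements of the associated Weyl groups. The realization of Salem numbers up to powers on other surfaces was studied by Brandhorst \cite{Br}.

Our starting point is the paper \cite{PZ} of Perroni and Zhang. They realized the Coxeter elements of $W(T_{p,q,r})$ by pseudo-automorphisms of blowups of products of projective spaces. These groups preserve a form of hyperbolic signature, so the dynamical degrees obtained are again Salem numbers. Further constructions are due to Bedford and Kim \cite{BK} and to Blanc \cite{Bl}; see the survey \cite{Be}. Bedford, Cantat and Kim \cite{BCK} found threefold examples with no invariant foliation. Oguiso and Truong \cite{OT} obtained primitive automorphisms with $d_1 \ne d_2$ on a rational quotient of an abelian threefold. For polynomial automorphisms of affine spaces of unbounded dimension, Blanc and van Santen \cite{BvS} realized all weak Perron numbers.

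As in \cite{PZ}, our maps come from Coxeter elements. The Cartan matrix, however, need not be symmetrizable: its entries are widths of lattice polytopes, and we adjust the polytopes until the Coxeter element contains a power of $A$. The reflections are realized by elementary transformations of blowups of toric varieties, in the manner of Gross, Hacking and Keel \cite{GHK}; related Weyl group actions appear in \cite{TT}, \cite{IIO} and \cite{MOT}. The idea of placing all the centers on a pointwise fixed anticanonical divisor is used in \cite{Bl}. The idea of realizing an eigenvalue by means of lattice points close to its eigenline goes back to Lind \cite{Li}.

We do not treat the cases of equality in \eqref{H1} and \eqref{H2}, and we make no claim about topological entropy.

The paper is arranged as follows. Section 2 contains the necessary conditions and the definition of the Coxeter elements. In Section 3 we state a geometric theorem and an arithmetic theorem, which are proved in Sections 4 and 5. The results above are deduced in Section 6.

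\section{Preliminaries}

\begin{setup}
{\rm Dynamical degrees (cf.~\cite{DS})}
\end{setup}

For a birational self-map $f$ of a smooth projective $n$-fold, the function $i \mapsto \log d_i(f)$ is concave on $\{0, \dots, n\}$ and vanishes at both ends. Moreover $d_i(f^{-1}) = d_{n-i}(f)$. A pseudo-automorphism is {\it $1$-stable}, that is, $(f^k)^* = (f^*)^k$ on $H^{1,1}(X)$. By \cite[Theorem 1]{Tr}, if $f$ is $1$-stable and $d_1(f)^2 > d_2(f)$, then $d_1(f)$ is a simple eigenvalue of $f^* | H^{1,1}(X)$, and it is the only eigenvalue of modulus greater than $\sqrt{d_2(f)}$.

\begin{proposition}\label{nec}
Let $f$ be a pseudo-automorphism of a smooth projective variety of dimension $n \ge 3$, with $\lambda := d_1(f) > 1$. Set $\mu := d_{n-1}(f)$. Then the eigenvalues of $f^* | N^1(X)$ can be listed as $\lambda, \nu_2, \dots, \nu_{d-1}, \mu^{-1}$, and \eqref{H1}, \eqref{H2} hold with non-strict inequalities.
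\end{proposition}

\begin{proof}
Both $f^*$ and its inverse preserve the pseudo-effective cone, so their spectral radii $\lambda$ and $\mu$ are eigenvalues. Concavity gives the weak form of \eqref{H1}, and also $d_2(f) \le \min\{\lambda^2, \mu^{n-2}\}$. We have $|\nu_i|^2 \le d_2(f)$: this is trivial if $d_2(f) = \lambda^2$, and is Truong's theorem otherwise. The lower bound follows by considering $f^{-1}$.
\end{proof}

\begin{setup}
{\rm Polytope data and Coxeter elements}
\end{setup}

Let $\Gamma$ be a lattice of rank $n \ge 3$, with dual $\Gamma^*$. The {\it width} of a polytope $\Delta \subset \Gamma^*_{\R}$ at a vector $e \in \Gamma$ is
$$\wid(\Delta, e) := \max_{\xi \in \Delta} \xi(e) - \min_{\xi \in \Delta} \xi(e).$$
Widths are additive under Minkowski sums.

\begin{definition}
A {\it polytope datum} of rank $n$ consists of:
\begin{itemize}
\item[(i)] pairwise non-proportional primitive vectors $e_1, \dots, e_r \in \Gamma$ which span $\Gamma_{\R}$, with $r > n$;
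\item[(ii)] lattice polytopes $\Delta_j \subset e_j^{\perp}$, each a neighbourhood of $0$ in $e_j^{\perp}$, such that
$$a_{ji} := \wid(\Delta_j, e_i) \ge 3 \qquad (i \ne j).$$
\end{itemize}
Let $s_j \in \GL_r(\Z)$ be the reflection which replaces the coordinate $y_j$ by $-y_j + \sum_{i \ne j} a_{ji} y_i$ and keeps the other coordinates. The {\it Coxeter element} of the datum is $w := s_1 s_2 \cdots s_r$.
\end{definition}

We read the indices of $e_j$, $\Delta_j$ and $a_{ji}$ modulo $r$. For a sequence $(y_j)_{j \in \Z}$ of numbers or vectors, consider the equations
\begin{equation}
y_j + y_{j+r} = \sum_{j < i < j+r} a_{ji}\, y_i . \tag{$R_j$}
\end{equation}
The left side minus the right side is the {\it defect} of the sequence at $j$. A {\it solution} is a sequence all of whose defects vanish. The equations $(R_r), \dots, (R_1)$ say precisely that
\begin{equation}\label{shift}
w(y_{r+1}, \dots, y_{2r}) = (y_1, \dots, y_r).
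\end{equation}

\begin{lemma}\label{cox}
Let $\Lambda > 1$ and $T \in \GL_d(\Q)$.
\begin{itemize}
\item[(1)] If there is a solution in $\Q^d$ such that $y_{j+r} = T y_j$ and $y_1, \dots, y_r$ span $\Q^d$, then the restriction of $w$ to some invariant subspace of $\Q^r$ is conjugate to $T^{-1}$.
\item[(2)] If there is a solution in positive real numbers with $y_{j+r} = \Lambda^{-1} y_j$ $($resp. $y_{j+r} = \Lambda y_j)$, then $\Lambda$ is the spectral radius of $w$ $($resp. $w^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The map $\xi \mapsto (\xi(y_1), \dots, \xi(y_r))$ is injective on $(\Q^d)^*$. By \eqref{shift} it intertwines the transpose of $T^{-1}$ with $w$. Every matrix is conjugate to its transpose.

(2) If $x_{j+1} \ge \dots \ge x_{j+r} \ge 0$ and $x_j$ is defined by $(R_j)$, then $x_j \ge 3x_{j+1} - x_{j+r} \ge x_{j+1}$. Hence $w$ maps the cone $\{x_1 \ge \dots \ge x_r \ge 0\}$ into itself. A positive solution with $y_{j+r} = \Lambda^{-1} y_j$ satisfies $2y_j > 3y_{j+1}$. It therefore gives an eigenvector in the interior of this cone, and its eigenvalue $\Lambda$ is the spectral radius. For $w^{-1}$, reverse the order of the indices.
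\end{proof}

\section{Main Theorems}

Theorem \ref{ThA} is a combination of the next two results. The first realizes the square of a Coxeter element geometrically.

\begin{theorem}\label{ThB}
Let $w$ be the Coxeter element of a polytope datum of rank $n \ge 3$. Then there are an iterated blowup $X \to \PP^n$ along smooth centers, a pseudo-automorphism $f$ of $X$ and an invariant subspace of $H^2(X, \Q)$ on which $f^*$ is conjugate to $w^2$, and modulo which $f^*$ is the identity. No positive iterate of $f$ preserves a distribution of rank strictly between $0$ and $n$.
\end{theorem}

The second produces Coxeter elements with prescribed eigenvalues.

\begin{theorem}\label{ThC}
Let $A$ be as in Theorem $\ref{ThA}$, with $\lambda \le \mu$. Let $v_+$ and $v_-$ be real eigenvectors for $\lambda$ and $\mu^{-1}$. For every sufficiently large $N$ there are a polytope datum of rank $n$ and a solution $(y_j)$ in $\Z^d$ such that $y_{j+r} = A^{-N} y_j$, the vectors $y_1, \dots, y_r$ generate $\Z^d$, and the components of each $y_j$ along $v_+$ and $v_-$ are positive.
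\end{theorem}

Here components are taken with respect to the decomposition into generalized eigenspaces of $A$.

\section{Proof of Theorem \ref{ThB}}

\begin{setup}
{\bf The varieties}
\end{setup}

Let $\TT = \Gamma \otimes \C^*$, and identify it with the open torus of $\PP^n$. Every complete toric variety with torus $\TT$ is dominated by one obtained from $\PP^n$ by successively blowing up smooth orbit closures \cite{DP}. So there is such an iterated blowup $Y \to \PP^n$ whose fan contains the rays through all the $\pm e_j$, and such that each function $\psi_j(e) := -\min_{\xi \in \Delta_j} \xi(e)$ is linear on each cone. Write $D_e$ for the toric divisor attached to a primitive ray generator $e$. After further blowups, the $2r$ divisors $D_{\pm e_j}$ are pairwise disjoint.

The divisor $H_j := \sum_e \psi_j(e) D_e$ is base point free, and its sections are the Laurent polynomials with exponents in $\Delta_j$. Choose general such polynomials $P_1, \dots, P_r$. Let $G_j^{\pm} \in |H_j|$ be defined by $P_j \pm 1$. Since $\dim \Delta_j = n - 1 \ge 2$, Bertini's theorem shows that $G_j^{\pm}$ and its intersections with $D_{e_j}$ and $D_{-e_j}$ are smooth and irreducible. These intersections meet the open orbits of $D_{\pm e_j}$, and are not contained in any $G_i^{\pm}$ with $i \ne j$.

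For $\eps \in \{\pm 1\}^r$, let $X_{\eps} \to Y$ be the blowup of the $2r$ disjoint subvarieties
$$G_j^{\eps_j} \cap D_{e_j}, \qquad G_j^{-\eps_j} \cap D_{-e_j} \qquad (1 \le j \le r),$$
with exceptional divisors $E_j$ and $E_j'$. We identify all the groups $\Pic (X_{\eps}) = H^2(X_{\eps}, \Z)$ with $\Pic (Y) \oplus \bigoplus_j (\Z E_j \oplus \Z E_j')$. Set
$$\alpha_j := H_j - E_j - E_j', \qquad \phi_j := \frac{P_j - 1}{P_j + 1}, \qquad \sigma_j(z) := e_j(\phi_j(z)) \cdot z,$$
where $e_j$ is viewed as a one-parameter subgroup of $\TT$. As $\phi_j$ is invariant under this subgroup, $\sigma_j$ is a birational self-map of $\TT$.

\begin{proposition}\label{refl}
Let $\eps'$ be obtained from $\eps$ by changing the $j$-th sign. Then $\sigma_j^{\eps_j} : X_{\eps} \dashrightarrow X_{\eps'}$ is a pseudo-isomorphism. Its pullback is $D \mapsto D - \alpha_j^{\vee}(D) \alpha_j$, where $\alpha_j^{\vee}$ is a linear form independent of $\eps$, and
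$$\alpha_j^{\vee}(E_i) = -\delta_{ij}, \qquad \alpha_j^{\vee}(\alpha_j) = 2, \qquad \alpha_j^{\vee}(\alpha_i) = -a_{ij} \quad (i \ne j).$$
\end{proposition}

\begin{proof}
The union of $\TT$ and the open orbits of $D_{\pm e_j}$ is a product $\PP^1 \times \TT'$. Let $x$ be a character which is a coordinate on $\PP^1$ vanishing along $D_{e_j}$. On this open set our map is
$$x \mapsto x \, \frac{P_j - \eps_j}{P_j + \eps_j}.$$
This is a pair of elementary transformations over two disjoint smooth divisors of $\TT'$. It blows up $\{x = 0,\ P_j = -\eps_j\}$ and $\{x = \infty,\ P_j = \eps_j\}$. It then contracts the strict transforms of $\{P_j = -\eps_j\}$ and $\{P_j = \eps_j\}$ into $\{x = \infty\}$ and $\{x = 0\}$ respectively. So it is an isomorphism between the preimages of $\PP^1 \times \TT'$ in $X_{\eps}$ and in $X_{\eps'}$.

On $Y^{\circ} := Y \setminus (G_j^+ \cup G_j^-)$ the function $\phi_j$ is a unit. Hence $\sigma_j$ is an automorphism of $Y^{\circ}$ preserving each toric divisor. For $i \ne j$ we have $\psi_j(\pm e_i) > 0$, so $P_j$ has a pole along $D_{\pm e_i}$, and $\phi_j = 1$ there. Thus $\sigma_j$ fixes $D_{\pm e_i} \cap Y^{\circ}$ pointwise, and our map lifts to an isomorphism between the preimages of $Y^{\circ}$. Every prime divisor of $X_{\eps}$ or $X_{\eps'}$ meets one of the two open sets just considered. This proves the first assertion.

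The pullback fixes the strict transforms of all the $D_e$, as well as $E_i$ and $E_i'$ for $i \ne j$. It sends $E_j$ to the strict transform of $G_j^{-\eps_j}$, whose class is $H_j - E_j' = E_j + \alpha_j$. Similarly it sends $E_j'$ to $E_j' + \alpha_j$. So it adds $\alpha_j$ to the total transforms of $D_{e_j}$ and $D_{-e_j}$, and fixes those of the other $D_e$. In particular it sends $H_i$ to
$$H_i + (\psi_i(e_j) + \psi_i(-e_j)) \alpha_j,$$
which is $H_i + a_{ij} \alpha_j$ for $i \ne j$, and $H_j$ for $i = j$. The formulas follow.
\end{proof}

Set $X := X_{(1, \dots, 1)}$ and
$$f := \sigma_1^{-1} \circ \cdots \circ \sigma_r^{-1} \circ \sigma_1 \circ \cdots \circ \sigma_r .$$
Each sign changes twice, so $f$ is a pseudo-automorphism of $X$. The forms $\alpha_i^{\vee}$ are linearly independent. The transpose of the $j$-th pullback sends $\alpha_j^{\vee}$ to $-\alpha_j^{\vee}$, and $\alpha_i^{\vee}$ to $\alpha_i^{\vee} + a_{ji} \alpha_j^{\vee}$ for $i \ne j$. Thus it acts as $s_j$ on the span of these forms, and it acts trivially modulo this span. Hence the transpose of $f^*$ acts as $w^2$ on the span and trivially on the quotient. Since $f^*$ is conjugate to its transpose, the first part of Theorem \ref{ThB} is proved.

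\begin{setup}
{\bf Invariant distributions}
\end{setup}

A distribution $\FF$ of rank strictly between $0$ and $n$ is the kernel of a decomposable rational form $\omega$ on $\TT$. Write $\omega$ in a basis of translation invariant forms, and normalize it so that its coefficients are Laurent polynomials with no common factor. Let $\Pi$ be the convex hull of all the exponents which occur, and set $\deg_i \FF := \wid(\Pi, e_i)$. Let $\partial_i$ be the invariant vector field attached to $e_i$.

\begin{lemma}\label{NF}
Let $\FF' = (\sigma_j^{\pm 1})^* \FF$. Then $\deg_j \FF' = \deg_j \FF =: m$, and one of the following holds.
\begin{itemize}
\item[(a)] There is $\GG \in \{\FF, \FF'\}$ such that $\deg_i \GG > m$ for all $i \ne j$.
\item[(b)] $m = 0$, $\FF' = \FF$, and either $\partial_j$ is tangent to $\FF$ or $dP_j$ vanishes on $\FF$.
\end{itemize}
\end{lemma}

\begin{proof}
The statement is symmetric in $\FF$ and $\FF'$, so we may take $\FF' = \sigma_j^* \FF$. Write $P = P_j$ and $\phi = \phi_j$. With $x$ and $\TT'$ as above, there are forms $\beta_k, \gamma_k$ on $\TT'$ such that, up to a monomial factor,
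\begin{align*}
\omega &= \sum_{k=0}^m x^k (\gamma_k + d\log x \wedge \beta_k), \\
\sigma_j^* \omega &= \sum_{k=0}^m x^k \phi^k (\gamma_k + d\log \phi \wedge \beta_k + d\log x \wedge \beta_k).
\end{align*}
The normalized form $\omega'$ of $\FF'$ is $\sigma_j^* \omega$ multiplied by powers of $P+1$ and $P-1$. Hence $\deg_j \FF' = m$.

By a {\it coefficient} we now mean the Laurent polynomial on $\TT'$ which multiplies some $x^k$ times a basis form. If a non-zero coefficient of the normalized form of $\GG$ is divisible by $(P \pm 1)^c$, then $\deg_i \GG \ge c\, a_{ji} \ge 3c$ for all $i \ne j$.

Suppose $m > 0$. For $k = 0$ and $k = m$, choose a non-zero coefficient $g_k$ of $\beta_k$, or of $\gamma_k$ if $\beta_k = 0$. The corresponding coefficients of $\omega'$ satisfy $g_m'/g_0' = \phi^m g_m/g_0$. So $g_0'$ or $g_m$ is divisible by $(P+1)^c$ with $c \ge m/2$, and (a) holds.

Suppose $m = 0$. Then
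$$\sigma_j^* \omega = \omega + \frac{2\, dP \wedge \beta_0}{P^2 - 1}.$$
If the last term has a pole on $\TT$, then the coefficients of $\omega'$ which come from $\beta_0$ are divisible by $P+1$ or by $P-1$, and (a) holds with $\GG=\FF'$. If it is non-zero and has no pole, then $P^2 - 1$ divides $dP \wedge \beta_0$, whose exponents lie in $\Delta_j + \Pi$. This gives $2a_{ji} \le a_{ji} + \deg_i \FF$, and (a) holds with $\GG=\FF$. Finally, if $dP \wedge \beta_0 = 0$, then $\FF' = \FF$. The form $\beta_0$ is the contraction of $\omega$ with $\partial_j$. Either it vanishes, or it is decomposable with kernel $\FF + \langle \partial_j \rangle$, and $dP$ vanishes on this kernel. So (b) holds.
\end{proof}

Suppose that an iterate of $f$ preserves $\FF$. Pulling back by one factor $\sigma_j^{\pm 1}$ at a time, we get a cycle of distributions in which consecutive steps have different indices $j$. Consider a step for which the number $m$ of Lemma \ref{NF} is largest. In case (a), an adjacent step would have a larger $m$. So case (b) holds and the largest $m$ is zero. The same argument now applies to every step. Hence all the distributions in the cycle equal $\FF$, and for each $j$ either $\partial_j$ is tangent to $\FF$ or $dP_j$ vanishes on $\FF$.

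We have $\partial_i P_j \ne 0$ for $i \ne j$. So if one $\partial_i$ is tangent to $\FF$, then all are, and $\FF$ has rank $n$. Otherwise all the $dP_j$ vanish on $\FF$. At the identity of $\TT$, the $dP_j$ are general vectors of $r > n$ distinct hyperplanes $e_j^{\perp}$, so they span the cotangent space. Then $\FF$ has rank $0$. Both cases are excluded, and Theorem \ref{ThB} is proved.

\section{Proof of Theorem \ref{ThC}}

We first construct polytopes for which many widths can be changed independently. We then find a real sequence in the plane spanned by $v_+$ and $v_-$ which is almost a solution. Finally we move it into $\Z^d$, adding some auxiliary vectors. These serve as digits in which the defects can be expanded, and the coefficients of the expansions tell us how to change the widths.

\begin{setup}
{\bf Flexible polytopes}
\end{setup}

Fix an integer $U \ge 3$. Let $Q$ be an integer which is large in terms of $n$ and $U$. Let $Z \ge 1$ be an integer, with $Z = 1$ if $n = 3$. Let $\mathbf b_k$ $(k \in \Z/n)$ be the standard basis of $\Z^n$, with coordinates $z_k$. Set
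$$\Gamma := \Bigl\{ z \in \Z^n : \sum_k z_k \equiv 0 \bmod Q \Bigr\}, \qquad h := \frac{1}{Q} \sum_k z_k \in \Gamma^*,$$
$$e(k, v) := (vQ - 1)\, \mathbf b_k + \mathbf b_{k+1} \in \Gamma \qquad (k \in \Z/n,\ 1 \le v \le U).$$
These vectors are primitive and pairwise non-proportional, and $h(e(k,v)) = v$. We write $x \asymp y$ if $x = O(y)$ and $y = O(x)$. In the next lemma the implied constants depend only on $n$ and $U$.

\begin{lemma}\label{flex}
For each $(k, u)$ and each integer $W \ge 1$ there is a lattice polytope $\Delta \subset e(k,u)^{\perp}$, a neighbourhood of $0$ in this hyperplane, whose widths $a(t, v) := \wid(\Delta, e(k+t, v))$ have the following properties.
\begin{itemize}
\item[(1)] $a(0, v) = (2U+2) W |u - v|$.
\item[(2)] For $1 \le t \le n-1$, the function $v \mapsto a(t, v)$ is a polynomial of degree at most $2$, and $a(t, v) \asymp W Z Q^t$.
\item[(3)] Set $F_1 = Q$ and $F_t = ZQ^t$ for $t \ge 2$. Let integers $\tau(t, v)$ with $|\tau(t,v)| \le WF_t/8$ be given for $1 \le t \le n-2$ and $1 \le v \le U$. Then $\Delta$ can be replaced by another lattice neighbourhood of $0$ in $e(k,u)^{\perp}$, whose widths are $a(t,v) + \tau(t,v)$ for $1 \le t \le n-2$, and $a(t,v)$ for $t = 0$ and $t = n-1$.
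\end{itemize}
\end{lemma}

\begin{proof}
We may assume $k = 0$. The forms $p := uz_1 - h$ and $z_2, \dots, z_{n-1}$ are a basis of the real hyperplane $e(0,u)^{\perp}$. The value of $p$ at $e(t, v)$ is $u - v$ for $t = 0$, is $v(uQ-1) - u$ for $t = 1$, and is $-v$ for $2 \le t \le n-1$. Set
\begin{align*}
\eta_1 &:= p + uz_2, & \kappa_1 &:= uQ - 1, \\
\eta_t &:= ZQ^{t-1}(z_t + z_{t+1}), & \kappa_t &:= ZQ^t \qquad (2 \le t \le n-2).
\end{align*}
Then $\eta_t(e(t,v)) = \kappa_t v$ and $\eta_t(e(t+1, v)) = O(\kappa_t)$. Put $\tau(t, 0) := 0$, and note that $|\tau(t,s)| \le W\kappa_t/4$. For $1 \le t \le n-2$, let $\Delta^{(t)}$ be the convex hull of $0$ and the forms
$$\xi_s := 2Ws\, \eta_t + \bigl( W\kappa_t (2U^2 - s^2) + \tau(t, s) \bigr) z_{t+1} \qquad (0 \le s \le U).$$

At $e(t, v)$ the form $\xi_s$ takes the positive value
$$W\kappa_t \bigl(2U^2 + v^2 - (s-v)^2 \bigr) + \tau(t, s),$$
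which is largest for $s = v$. So the width of $\Delta^{(t)}$ there is $W\kappa_t(2U^2 + v^2) + \tau(t, v)$.

At $e(t+1, v)$ it takes the value
$$(vQ - 1)\bigl(W\kappa_t(2U^2 - s^2) + \tau(t,s)\bigr) + O(W\kappa_t).$$
As $Q$ is large, this is positive and is largest for $s = 0$. So the width there is $2U^2 W \kappa_t (vQ - 1)$.

At every other $e(t', v)$ the form $z_{t+1}$ vanishes, and the width is $2UW |\eta_t(e(t', v))|$. For $t = 1$ this equals $2UW|u-v|$ if $t' = 0$, and $2UWv$ otherwise. For $t \ge 2$ it equals $2UWZQ^{t-1}$ if $t' = t-1$, and zero otherwise.

Now take the Minkowski sum of the $\Delta^{(t)}$, of $W[-p, p]$, and of the $W[-z_t, z_t]$ for $2 \le t \le n-1$. For $\tau = 0$ it satisfies (1) and (2), and for arbitrary $\tau$ it gives (3).
\end{proof}

\begin{setup}\label{const}
{\bf Choice of constants}
\end{setup}

Set $L := \log \lambda$ and $L' := \log \mu$, so that $L \le L' < (n-1)L$. Decompose
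$$\R^d = \R v_+ \oplus V_> \oplus V_< \oplus \R v_-,$$
where $V_>$ and $V_<$ correspond to the $\nu_i$ with $|\nu_i| \ge 1$ and $|\nu_i| < 1$ respectively.

Consider parameters $\theta \in [0,1]$ and $\chi \ge 0$ such that $\theta\chi = 0$, and $\chi = 0$ if $n \le 4$. Set
\begin{align*}
\ell &:= 1 + \frac{\chi}{2}, & \ell' &:= \frac{n - 2 + n\theta + \chi}{2}, \\
\ell_> &:= \begin{cases} \ell & (n \ge 4), \\ (1 + 3\theta)/4 & (n = 3), \end{cases} & \ell_< &:= \frac{n - 2 + \chi}{2}.
\end{align*}
The ratio $\ell'/\ell$ takes every value in the interval $(1, n-1)$, and
$$\ell_> \ge \min\{\ell, \tfrac{n-2}{2} \ell'\}, \qquad \ell_< \ge \min\{\ell', \tfrac{n-2}{2} \ell\}.$$
Fix a small $\delta$ with $0 < \delta < L/200$, and choose $\theta$, $\chi$ and $q > 0$ such that
\begin{equation}\label{q}
q\ell = L - 9\delta, \qquad q\ell' = L' - 8\delta .
\end{equation}
By \eqref{H2}, if $\delta$ is small enough, we can fix $\eps \in (0, 1/10)$ such that
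\begin{equation}\label{slack}
-q(\ell_< - 5\eps) < \log |\nu_i| < q(\ell_> - 5\eps) \qquad (1 < i < d).
\end{equation}

Next we fix a large multiple $m$ of $4n$. Two more integers $J$ and $b$ will be fixed below, in this order. Finally $N$ tends to infinity. From now on, implied constants may depend on everything except $N$. Set
$$T := A^{-N}, \quad Q := \lceil e^{qN/m} \rceil, \quad Z := \lceil Q^{\chi} \rceil, \quad B := \lfloor Q^{\ell/3} \rfloor, \quad M := \mu^{2N}.$$
Then $\|T^{\pm 1}\| \le M$ for large $N$. We write $x \approx y$ if $Q^{-C} \le x/y \le Q^C$ for all large $N$, where $C$ depends only on $n$ and $\chi$. Since $m$ is large, any such factor $Q^C$ which occurs below is smaller than $e^{\delta N/10}$.

\begin{setup}
{\bf The initial datum}
\end{setup}

Let $S_0$ be the set of integers congruent modulo $m$ to one of $0, 1, \dots, 4\lfloor \theta m/4 \rfloor$. Set
$$S := 2\Z \cup S_0, \qquad S_- := 2\Z, \qquad S_+ := \begin{cases} 2\Z & (n \ge 4), \\ 4\Z \cup S_0 & (n = 3). \end{cases}$$
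The gaps between consecutive elements of $S$ have length $1$ or $2$. Up to an absolutely bounded error, one period contains $\theta m$ gaps of length $1$ and $(1 - \theta)m/2$ gaps of length $2$. For $l \in S_+$, let $l^+$ be the next element of $S_+$. Thus $l^+ - l = 2$ if $n \ge 4$, and $l^+ - l \in \{1, 4\}$ if $n = 3$.

Set $U := b\, |S \cap [0, m)| + 2$. Divide $\{1, \dots, U-2\}$ into intervals $I_l$ of $b$ consecutive integers, one for each $l \in S \cap [0, m)$. List the vectors $e(l, v)$ with $v \in I_l$, by increasing $l$ and then by increasing $v$, as $e_1, \dots, e_{r-2}$. Add two more:
$$e_{r-1} := e(0, U-1), \qquad e_r := e(0, U).$$
The indices belonging to a given $l$ form the {\it block} $l$. We define blocks for all $l \in S$ by letting block $l + m$ be the translate of block $l$ by $r$. The indices congruent to $-1$ or $0$ modulo $r$ lie in no block.

Let $\Delta_j$ be given by Lemma \ref{flex} with $W = W_j$, where
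$$W_1 = \dots = W_{r-2} = 1, \qquad W_{r-1} = \lceil e^{2\delta N} \rceil, \qquad W_r = \lceil e^{4\delta N} \rceil,$$
and the index of $W_j$ is read modulo $r$. To $\Delta_r$ we add the two segments $[0, cp]$ and $[0, c'\zeta]$, where
$$p := Uz_1 - h, \qquad \zeta := z_2 + \dots + z_{n-1},$$
and $c, c' \ge 0$ are integers chosen in the next lemma. This is a polytope datum. It has the following property.
\begin{itemize}
\item[$(*)$] On a block which contains no index congruent to $j$ modulo $r$, the function $i \mapsto a_{ji}$ is a polynomial of degree at most $2$.
\end{itemize}

\begin{lemma}\label{real}
There are $c, c' \le e^{8\delta N}$ and positive real sequences $(y_j^+)$, $(y_j^-)$ with
$$y_{j+r}^+ = \lambda^{-N} y_j^+, \qquad y_{j+r}^- = \mu^N y_j^-, \qquad \tfrac12 \le y_j^{\pm} \le M \quad (1 \le j \le r),$$
which have the following properties.
\begin{itemize}
\item[(1)] Their defects vanish at all $j \not\equiv 0 \pmod r$. At $j = 0$ the defects have modulus at most $e^{3\delta N} y_1^+$ and $e^{3\delta N} y_{r-2}^-$ respectively.
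\item[(2)] Let $j$ and $i$ lie in consecutive blocks $l < l'$. Then $y_j^+/y_i^+$ and $y_i^-/y_j^-$ lie between $B^{l'-l}$ and $e^{10\delta N}$. Both ratios are $\approx 1$ unless $m$ divides $l'$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $y_r^+ = y_0^- = 1$. The equations with index $\not\equiv 0$ become, for $1 \le j < r$,
\begin{equation}\label{sys}
\begin{aligned}
y_j^+ &= \sum_{j < i \le r} a_{ji} y_i^+ + \lambda^{-N} \Bigl( \sum_{1 \le i < j} a_{ji} y_i^+ - y_j^+ \Bigr), \\
y_j^- &= \sum_{0 \le i < j} a_{ji} y_i^- + \mu^{-N} \Bigl( \sum_{j < i < r} a_{ji} y_i^- - y_j^- \Bigr).
\end{aligned}
\end{equation}
They do not involve $c$ or $c'$. Let $\hat y_j^{\pm} \ge 1$ solve the triangular systems obtained by omitting the terms with $\lambda^{-N}$ and $\mu^{-N}$. Then $\hat y_j^+$ is the sum, over the increasing paths from $j$ to $r$, of the products of the entries along the path. Likewise $\hat y_j^-$ is a sum over the decreasing paths from $j$ to $0$. The number of paths does not depend on $N$.

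A step inside a block contributes a factor $\asymp 1$. A step across a gap of length $g$ between consecutive blocks contributes $\asymp ZQ^g$ forwards and $\asymp ZQ^{n-g}$ backwards. A longer step from block $l$ to block $l'$ contributes $O(ZQ^{l'-l})$ forwards, and $O(ZQ^{n-1})$ backwards. As $n - 1 \le 2(n-2)$, nothing is gained by skipping blocks. A step from a block to one of the indices $0$, $r-1$, $r$ contributes $\approx 1$, and a step from the index $r - 1$ contributes $\approx e^{2\delta N}$. Hence, for $j$ in a block $l \in [0,m)$,
$$\hat y_j^+ \approx e^{2\delta N} \prod ZQ^{g}, \qquad \hat y_j^- \approx \prod ZQ^{n-g},$$
where the products run over the gaps of $S$ in $[l, m)$ and in $[0, l]$ respectively. Counting the gaps and using \eqref{q}, we get
\begin{equation}\label{sizes}
\hat y_1^+ \approx e^{(L - 7\delta)N}, \quad \hat y_{r-1}^+ \approx e^{2\delta N}, \quad \hat y_{r-2}^- \approx e^{(L' - 8\delta)N}, \quad \hat y_{r-1}^- \approx e^{(L' - 6\delta)N}.
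\end{equation}

Now write \eqref{sys} in the unknowns $y_j^{\pm}/\hat y_j^{\pm}$. The triangular part is unipotent with entries of modulus at most $1$, so its inverse is bounded. By \eqref{sizes}, the omitted terms have coefficients $O(e^{-4\delta N})$. So \eqref{sys} has a solution with $y_j^{\pm}/\hat y_j^{\pm} \to 1$.

This gives the upper bounds in (2); when $m$ divides $l'$, the two ratios are $\approx e^{9\delta N}$ and $\approx e^{8\delta N}$. For the lower bounds, $(R_j)$ and $(R_{i-r})$ give $2y_j^+ \ge a_{ji} y_i^+$ and $2y_i^- \ge a_{ij} y_j^-$. Both entries are at least a constant times $ZQ$, and $B^2 = o(ZQ)$.

The two remaining equations $(R_0)$ read
$$(1 + \lambda^{-N},\ 1 + \mu^{-N}) = \sum_{0 < i < r} a_{ri}\, (\lambda^{-N} y_i^+,\ \mu^{-N} y_i^-).$$
We have $|p(e_i)| \approx 1$ for $0 < i < r$. Also $\zeta(e(k,v)) \approx 1$ for $k \not\equiv 0 \pmod n$, whereas $\zeta(e(0,v)) = 0$; in particular $\zeta(e_{r-1}) = 0$. So the polytope from Lemma \ref{flex} and the segments $[0,p]$ and $[0,\zeta]$ contribute to the right side vectors whose coordinates are, in the sense of $\approx$,
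$$(e^{-3\delta N}, e^{-2\delta N}), \qquad (e^{-7\delta N}, e^{-6\delta N}), \qquad (e^{-7\delta N}, e^{-8\delta N}).$$
The first vector tends to $0$, and the slopes of the other two tend to $\infty$ and to $0$. Hence both equations hold for some positive real numbers $c, c' \le e^{8\delta N}$. Replacing these by their integer parts gives (1).
\end{proof}

From now on all the entries $a_{ji}$ are fixed, and they are at most $M$.

\begin{setup}
{\bf Digits}
\end{setup}

Set
$$g_j := M^{10} (y_j^+ v_+ + y_j^- v_-), \qquad \text{so that} \quad g_{j+r} = Tg_j.$$
For $k \in 4\Z$, let $\gamma_k$ be the vector $g_j$ at the first index $j$ of block $k$. Write $\gamma_k = \gamma_k^+ + \gamma_k^-$ with $\gamma_k^{\pm} \in \R v_{\pm}$. In what follows, $k$ always denotes a multiple of $4$.

Define numbers $\rho_l$ for $l \in S_+ \cap [0, m]$ and $\rho_l'$ for $l \in S_- \cap [-2, m-2]$ by
$$\rho_m = \rho'_{-2} = M^{10}, \qquad \rho_l = Q^{t + \chi - 4\eps} \rho_{l^+}, \qquad \rho'_l = Q^{n - 2 + \chi - 4\eps} \rho'_{l-2}.$$
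Here $t$ is the residue of $l^+ - l$ modulo $n$, which is $2$ for $n \ge 4$ and $1$ for $n = 3$. Then $\rho_0/\rho_m \ge Q^{(\ell_> - 4\eps)m - 3}$ and $\rho'_{m-2}/\rho'_{-2} \ge Q^{(\ell_< - 4\eps)m}$. As $m$ is large, \eqref{slack} gives
\begin{equation}\label{gain}
\|T^{-1}|_{V_>}\| \le \rho_0/\rho_m, \qquad \|T|_{V_<}\| \le \rho'_{m-2}/\rho'_{-2}.
\end{equation}
The norms of $T|_{V_>}$ and $T^{-1}|_{V_<}$ grow at most polynomially in $N$, so they are at most $Q^{\eps}$.

Fix bases of $V_>$ and $V_<$. For $l \in S \cap [0, m)$, let $\DD_l$ be the set of the following vectors, in which $s \ge 0$ is an integer:
\begin{itemize}
\item[(D0)] $B^s v$, for $v$ in the standard basis of $\Z^d$ and $B^s \le M^4$;
\item[(D1)] if $l \in S_+$: \ $B^s \gamma_k^+$, for $0 < k - l \le J$ and $s \le (k-l)/4$;\\
if $l \in S_-$: \ $B^s \gamma_k^-$, for $0 < l - k \le J$ and $s \le (l-k)/4$;
\item[(D2)] if $l \in S_+$: \ $\rho_l B^{-s} v$, for $v$ in the basis of $V_>$ and $s \le J$;\\
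if $l \in S_-$: \ $\rho'_l B^{-s} v$, for $v$ in the basis of $V_<$ and $s \le J$.
\end{itemize}
Extend the definition by $\DD_{l+m} := T\DD_l$. The description (D1) is then valid for all $l$.

We fix $J > 3m$ so large that all the $\rho_l B^{-J}$ and $\rho'_l B^{-J}$ are at most $M^{-1}$, and that
\begin{equation}\label{tail}
B^{|k-l|/4}\, \|\gamma_k^{\pm}\| \le 1 \quad \text{if } l \in S \cap [0, 2m) \text{ and } \pm(k - l) \ge J - m.
\end{equation}
This is possible because Lemma \ref{real} gives $\|\gamma_k^{\pm}\| = O(M^{12} B^{-|k-l|})$ in this range. Neither $J$ nor an upper bound $R$ for the cardinalities $|\DD_l|$ depends on $b$ or on $N$, provided that $N$ is large.

Let $-1 \le j \le r-2$. Let $l(j)$ be the block containing $j$, and put $l(-1) = l(0) = 0$. We say that a block $l'$ is {\it linked} to $j$ if $l(j) < l' < l(j) + m$ and the residue $t$ of $l' - l(j)$ modulo $n$ satisfies $1 \le t \le n-2$, with $t \ge 2$ in case $\chi > 0$. We then set
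$$F(j, l') := W_j Q^{t + \chi}, \qquad \text{so that} \quad BQ^{3\eps} \le F(j,l') \le M.$$
By Lemma \ref{flex}(3), the entries $a_{ji}$ with $i$ in linked blocks $l'$ can be changed independently, by any integers of modulus at most $F(j, l')/8$.

If $l = l(j) \in S_+$, then block $l^+$ is linked to $j$. If $l \in S_-$, then block $l + m - 2$ is linked to $j$. Moreover, any $4n$ consecutive integers strictly between $l$ and $l + m$ contain a linked block in $S_+ \cap S_-$. For $n = 3$, take a multiple of $4$ congruent to $l+1$ modulo $3$. For $n \ge 4$, take an even integer congruent to $l + 1$ or $l + 2$ modulo $2n$; note that $l$ can be odd only if $\chi = 0$.

\begin{definition}
A vector of $\R^d$, depending on $N$, is {\it $j$-reachable} if it differs by $O(1)$ from a sum
$$\sum_{l'} \sum_x c_{l',x}\, x, \qquad c_{l',x} \in \Z, \quad c_{l',x} = O\bigl(F(j,l')\, Q^{-3\eps}\bigr).$$
Here $l'$ runs over the blocks linked to $j$, and $x$ runs over $\DD_{l'}$, together with $\gamma_{l'}$ if $4$ divides $l'$.
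\end{definition}

We shall use {\it greedy expansion}. Suppose that $x_1 \ge \dots \ge x_s > 0$ and $x_i \le Kx_{i+1}$ for all $i$. Then every real number of modulus at most $Kx_1$ is within $x_s$ of an integer combination of the $x_i$ with coefficients of modulus at most $K$.

\begin{lemma}\label{reach}
Let $-1 \le j \le r-2$.
\begin{itemize}
\item[(1)] Every vector of norm $O(M^6)$ is $j$-reachable.
\item[(2)] The defect of $(g_i)$ at $0$ is $0$-reachable.
\item[(3)] If $j$ lies in block $l$ and $x \in \DD_l$, then $x$ and $Tx$ are $j$-reachable.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{real}(2), the ratios $\|\gamma_{k-4}^+\|/\|\gamma_k^+\|$ and $\|\gamma_k^-\|/\|\gamma_{k-4}^-\|$ lie between $1$ and $e^{11\delta N}$, and are $\approx 1$ unless $m$ divides $k$. On the other hand $B^{m/4 - 1} \approx e^{(L - 9\delta)N/12}$, which exceeds $e^{15\delta N}$. This shows the following, for $l' \in S_{\pm}$.
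\begin{itemize}
\item[$(**)$] If $m - 4 \le \pm(k - l') \le J$, then the norms of the vectors $B^s \gamma_k^{\pm} \in \DD_{l'}$ increase by factors of $B$ from $\|\gamma_k^{\pm}\|$ to beyond $\|\gamma_{k \mp 4}^{\pm}\|$.
\end{itemize}

(1) Choose a linked block $l' \in S_+ \cap S_-$; then $0 < l' < 2m$. We treat the four components of the vector separately. Both $\gamma_{3m}^+$ and $\gamma_{-m}^-$ have norm at least $M^7$. By $(**)$ and \eqref{tail}, greedy expansion with $K = B$ handles the components along $v_+$ and $v_-$. For the components in $V_>$ and $V_<$ we use (D2), after applying $T^{-1}$ if $l' \ge m$. This works because all the $\rho_l$ and $\rho_l'$ are at least $M^{10}$.

(2) For $j = 0$ we may use coefficients of size $K = e^{4\delta N}$. The set $\DD_{0^+}$ contains $\gamma_8^+$, of norm $\approx M^{10} y_1^+$. The ratio of the norms of consecutive terms of $\gamma_8^+, \gamma_{12}^+, \dots$ is at most $K$, except when we pass to a $\gamma_k^+$ with $m \mid k$. In that case $(**)$ supplies intermediate terms. By Lemma \ref{real}(1) and \eqref{tail}, greedy expansion handles the component of the defect along $v_+$.

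Similarly, $\DD_{m-2}$ contains $\gamma_{m-4}^-$, of norm $\approx M^{10} y_{r-2}^-$. In the sequence $\gamma_{m-4}^-, \gamma_{m-8}^-, \dots$ a ratio can exceed $K$ only when we pass to a $\gamma_k^-$ with $k \le -4$, and there $(**)$ applies. This handles the component along $v_-$.

(3) For $x$ of type (D0), apply (1).

Let $x = B^s \gamma_k^+$. Then $x$ and $Tx$ are the vectors $B^s \gamma_{k'}^+$ with $k' \in \{k, k+m\}$, and $k' \ge l^+$. There are three cases.
\begin{itemize}
\item[(i)] If $l^+ < k' \le l^+ + J$, the vector is $1$ or $B$ times an element of $\DD_{l^+}$, because $l^+ - l \le 4$.
\item[(ii)] If $k' > l^+ + J$, it has norm at most $1$ by \eqref{tail}.
\item[(iii)] If $k' = l^+$, then $s \le 1$ and $\gamma_{k'}^+ = \gamma_{l^+} - \gamma_{l^+}^-$. Here $\gamma_{l^+}^-$ belongs to $\DD_{l'}$ for any linked block $l' \in S_-$ with $l' > l^+$.
\end{itemize}
In each case the vector is $j$-reachable.

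Let $x = B^s \gamma_k^-$, and put $l^- := l + m - 2$. Then $x$ and $Tx$ are the vectors $B^s \gamma_{k'}^-$ with $k' \in \{k, k+m\}$, and $k' \le l^-$. If $l^- - J \le k' < l^-$, the vector is $1$ or $B$ times an element of $\DD_{l^-}$. If $k' < l^- - J$, then $k'=k$ and \eqref{tail} applies. If $k' = l^-$, then $s = 0$ and the vector is $\gamma_{l^-} - \gamma_{l^-}^+$, where $\gamma_{l^-}^+ \in \DD_{l'}$ for any linked block $l' \in S_+$ with $l' < l^-$.

Let $x \in V_>$ be of type (D2). Both $x$ and $Tx$ have norm
$$O(Q^{\eps} \rho_l) = O\bigl(F(j, l^+)\, Q^{-3\eps} \rho_{l^+}\bigr).$$
If $l^+ < m$, expand them greedily in $\DD_{l^+}$. If $l^+ = m$, then by \eqref{gain} their images under $T^{-1}$ satisfy the same bound with $\rho_0$ in place of $\rho_m$. Expand these images in $\DD_0$ and apply $T$.

Finally let $x \in V_<$ be of type (D2). Both $x$ and $T^{-1}x$ have norm $O(F(j, l^-)\, Q^{-3\eps} \rho'_{l-2})$. If $l \ge 2$, expand them in $\DD_{l-2}$ and apply $T$. If $l = 0$, then by \eqref{gain} the vectors $Tx$ and $x$ satisfy the same bound with $\rho'_{m-2}$ in place of $\rho'_{-2}$, and we expand them in $\DD_{m-2}$.
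\end{proof}

\begin{setup}
{\bf The integral sequence}
\end{setup}

For $1 \le j \le r$, let $\bar g_j \in \Z^d$ be a lattice point nearest to $g_j$. For $x \in \DD_l$ with $0 \le l < m$, let $\bar x \in \Z^d$ be a lattice point nearest to $x$. Extend these choices to all $j$ and $l$ by applying powers of $T$, which preserves $\Z^d$. This also defines $\bar\gamma_k$. For $-1 \le j < 2r$ and $0 \le l < 2m$, the rounding errors are $O(M)$.

Fix $b_0$, independent of $N$, such that $Q^{\eps b_0} > M^{13d}$, and set $b := Rb_0 + 4$. Consider a block $l \in [0, m)$. Set aside its first index and its last three indices. Among the others, assign a set of $b_0$ indices to each $x \in \DD_l$, these sets being disjoint.

The vectors $\bar g_i$ in the block have norm $O(M^{11})$. Apply the pigeonhole principle to their combinations with integer coefficients in $[0, Q^{\eps}]$. We get a primitive integer vector $(\pi_i^x)$, supported on the set assigned to $x$, such that
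$$\sum_i \pi_i^x\, \bar g_i = 0, \qquad |\pi_i^x| \le Q^{\eps}.$$
Choose integers $\omega_i^x = O(Q^{\eps})$ on the same set with $\sum_i \pi_i^x \omega_i^x = 1$. (Start from any integer solution, and reduce all coordinates but one modulo the entry of $\pi^x$ of largest modulus.) Define $\omega_i^x$ on the last three indices so that
\begin{equation}\label{mom}
\sum_i \omega_i^x = \sum_i i\, \omega_i^x = \sum_i i^2 \omega_i^x = 0,
\end{equation}
and let $\omega_i^x = 0$ elsewhere. These three values are integers of size $O(Q^{\eps})$, because the Lagrange interpolation polynomials of three consecutive integers are integer-valued.

Now define
$$y_i := \bar g_i + \sum_{x \in \DD_l} \omega_i^x\, \bar x \quad (i \text{ in block } l), \qquad y_{r-1} := \bar g_{r-1}, \qquad y_r := \bar g_r,$$
and extend by $y_{i+r} := Ty_i$. By construction,
\begin{equation}\label{read}
\bar x = \sum_i \pi_i^x\, y_i \quad (x \in \DD_l), \qquad \bar\gamma_k = y_i \ \text{ for the first index $i$ of block $k$}.
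\end{equation}
Applying $T$ gives the same relations in every block. In particular, by (D0), the vectors $y_1, \dots, y_r$ generate $\Z^d$.

The components of $y_i$ along $v_{\pm}$ are positive. Indeed, for $1 \le i \le r$, those of $g_i$ are at least $M^{10}/2$. Rounding and the digits (D0) change them by $O(Q^{\eps} M^4)$. The digits (D2) have no such components. By Lemma \ref{real}(2), the digits (D1) change them by a proportion $O(Q^{\eps} B^{-3/4})$, which tends to $0$.

\begin{setup}
{\bf End of the proof}
\end{setup}

Let $-1 \le j \le r-2$, and let $\Theta_j \in \Z^d$ be the defect of $(y_i)$ at $j$. The vectors $\bar g_i$ contribute the defect of $(g_i)$, which vanishes unless $j = 0$, and an error $O(M^2)$. By $(*)$ and \eqref{mom}, the digits of a block lying entirely between $j$ and $j + r$ contribute nothing. If $j$ lies in a block $l$, there remain the blocks $l$ and $l + m$. On these $a_{ji} = O(1)$, by Lemma \ref{flex}(1). Their digits therefore contribute an integer combination of the vectors $\bar x$ and $T\bar x$, for $x \in \DD_l$, with coefficients $O(Q^{\eps})$.

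By Lemma \ref{reach}(2) and (3), it follows that
$$\Theta_j = \sum_{l'} \sum_x c_{l',x}\, \bar x + \Theta_j', \qquad c_{l',x} = O\bigl(F(j,l')\, Q^{-2\eps}\bigr), \qquad \Theta_j' = O(M^2).$$
Here the $c_{l',x}$ are integers, and $l'$ and $x$ range as in the definition of reachability. The remainder $\Theta_j'$ lies in $\Z^d$, and $T^{-1}\Theta_j'$ is a lattice vector of norm $O(M^3)$. Expanding coordinates in base $B$, we can write $\Theta_j'$ {\it exactly} as a combination of the digits (D0) of any one linked block, with coefficients of modulus at most $B$. By \eqref{read}, we conclude that
$$\Theta_j = \sum_{l'}\ \sum_{i \text{ in block } l'} \tau_{ji}\, y_i, \qquad \tau_{ji} \in \Z, \quad \tau_{ji} = O\bigl(F(j,l')\, Q^{-\eps}\bigr),$$
where $l'$ runs over the blocks linked to $j$.

For large $N$, Lemma \ref{flex}(3) allows us to modify $\Delta_j$ so that $a_{ji}$ becomes $a_{ji} + \tau_{ji}$ for these $i$, while its widths at the other vectors $e_i$ are unchanged. For $j = 0$ we keep the two extra segments. All the widths $a_{ji}$ with $i \not\equiv j$ remain at least $3$, and $(R_j)$ now holds.

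The indices $-1, \dots, r-2$ are distinct modulo $r$, and $(R_j)$ involves only the polytope $\Delta_j$. So the modifications can be made for all $j$ at once. Then $(y_i)$ is a solution for the new datum. This proves Theorem \ref{ThC}.

\section{Proof of Theorem \ref{ThA} and of the Corollaries}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

The statement is invariant under replacing $A$ and $f$ by their inverses, so we may assume $\lambda \le \mu$. Write $k = 2N$, and take the datum given by Theorem \ref{ThC}. The components of $(y_j)$ along $v_+$ and $v_-$ are positive solutions. By Lemma \ref{cox}, the spectral radii of $w$ and $w^{-1}$ are $\lambda^N$ and $\mu^N$, and $A^N$ is conjugate to a restriction of $w$. Now apply Theorem \ref{ThB}.

\begin{setup}
{\bf Proof of Corollary \ref{Cor1}}
\end{setup}

Let $C$ be the companion matrix of $\lambda$, and assume that the condition holds.

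Suppose first that $|\lambda_d| \le \lambda^{-(n-2)/2}$. Then no other conjugate has the same modulus as $\lambda_d$, so $\lambda_d$ is real. The matrix $A = C^2$, with extreme eigenvalues $\lambda^2$ and $\lambda_d^2$, satisfies \eqref{H1} and \eqref{H2}. For $n = 3$ this is the stated condition. For $n \ge 4$ one also uses $|\lambda_d|^{-1} \ge \lambda$.

Suppose now that $|\lambda_d| > \lambda^{-(n-2)/2}$. Choose $s \in (n-2, n-1)$ so close to $n - 1$ that $|\lambda_2| < \lambda^{s(n-2)/2}$. Fix a totally real number field of degree $n + 1$. By Dirichlet's unit theorem, for every $k \ge 1$ it has a totally positive unit whose vector of logarithms is within a bounded distance of
$$k \log \lambda \cdot (-s,\ s/n, \dots, s/n).$$
Let $A$ be the direct sum of $C^k$ and the multiplication by this unit on the ring of integers. Since $s/n < \min\{1, s(n-2)/2\}$, this matrix satisfies \eqref{H1} and \eqref{H2} for large $k$. In both cases Theorem \ref{ThA} applies.

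Conversely, let $d_1(f) = \lambda^k$ and $\mu = d_{n-1}(f)$. The numbers $\lambda_i^k$ are eigenvalues of $f^*$. They are distinct, since an equality $\lambda_i^k = \lambda_j^k$ is Galois conjugate to one involving $\lambda$, which is a Perron unit. By Proposition \ref{nec}, they all have modulus at least $\mu^{-1} \ge \lambda^{-k(n-1)}$, and at most one has modulus less than $\lambda^{-k(n-2)/2}$. If $n = 3$ and $|\lambda_d| < \lambda^{-1/2}$, then $\lambda_d^k = \mu^{-1}$, and the same proposition gives $|\lambda_i|^2 \le |\lambda_d|^{-1}$ for $1 < i < d$.

\begin{setup}
{\bf Proof of Corollary \ref{Cor2}}
\end{setup}

The number $d_1(f)$ is an eigenvalue of largest modulus of a lattice automorphism. So it is a weak Perron unit if it exceeds $1$.

Conversely, some power of a weak Perron unit $\lambda$ is a Perron unit (cf.~\cite{Bo}). By Corollary \ref{Cor1} with $n$ large, $\lambda^k = d_1(g)$ for some $k \ge 1$ and some pseudo-automorphism $g$ of an iterated blowup $X$ of $\PP^n$. The product $X^k$ is an iterated blowup of $(\PP^n)^k$ along smooth centers. It carries the pseudo-automorphism
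$$f(x_1, \dots, x_k) := (x_2, \dots, x_k, g(x_1)).$$
Since $f^k = g \times \dots \times g$, we have $d_1(f) = \lambda$.

\end{document}
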